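\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{url}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{conj}[theorem]{\bf Conjecture}
\newtheorem{cor}[theorem]{\bf Corollary}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{claim}[theorem]{\bf Claim}
\newtheorem{prob}[theorem]{\bf Problem}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{\bf Definition}

\DeclareMathOperator{\ex}{ex}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\title{The Tur\'an number of layered degenerate graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A graph is $r$-layered if its vertices can be arranged in layers so that edges only join consecutive layers and each vertex has at most $r$ neighbours in the layer before its own. Examples are the $r$-degenerate blow-ups of trees, for which Grzesik, Janzer and Nagy proved the bound $O(n^{2-1/r})$ conjectured by Erd\H{o}s. We show that every $r$-layered graph has Tur\'an number $O(n^{2-1/(r+2)})$, and $O(n^{2-1/(r+1)})$ if it has three layers. The latter exponent is best possible for every $r\ge2$, even among graphs of large girth. In particular, there are $2$-degenerate bipartite graphs with Tur\'an number $\Omega(n^{5/3-\eps})$, which strengthens OpenAI's recent disproof of the conjecture. We also extend the bound $O(n^{2-1/r})$ from blow-ups of trees to a class containing all bipartite graphs of treewidth at most $r$.
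\end{abstract}

\section{Introduction}

The Tur\'an number $\ex(n,H)$ of a graph $H$ is the largest number of edges in a graph on $n$ vertices with no subgraph isomorphic to $H$. When $H$ is bipartite, its growth rate is known only in special cases; see \cite{FS} for a survey.

K\H{o}v\'ari, S\'os and Tur\'an \cite{KST} showed that $\ex(n,K_{r,t})=O(n^{2-1/r})$. Recall that a graph is \emph{$r$-degenerate} if its vertices can be ordered so that each has at most $r$ earlier neighbours. In 1967 Erd\H{o}s suggested that this property alone is responsible for the bound.

\begin{conj}[Erd\H{o}s \cite{Erdos}]\label{erdos}
Every $r$-degenerate bipartite graph $H$ satisfies $\ex(n,H)=O(n^{2-\frac1r})$.
\end{conj}

F\"uredi \cite{Furedi} proved this when all degrees on one side of $H$ are at most $r$. The best general upper bound known is $O(n^{2-\frac1{4r}})$, due to Alon, Krivelevich and Sudakov \cite{AKS}.

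Grzesik, Janzer and Nagy \cite{GJN} confirmed the conjecture for two larger families. An \emph{$(r,t)$-blownup tree} is built from an independent block of $r$ vertices by repeatedly adding an independent block of $t\ge r$ new vertices and joining it completely to $r$ vertices of a single earlier block. Every $r$-degenerate blow-up of a tree is contained in such a graph. For the second family, start from $K_{r,r}$, and in each round give every $r$-set lying in one colour class of the current graph $m$ new common neighbours. The \emph{complexity} of an $r$-degenerate bipartite graph $H$ is the least number of rounds after which, for some $m$, the graph contains $H$.

\begin{theorem}[Grzesik, Janzer, Nagy \cite{GJN}]\label{gjn}
If $H$ is an $(r,t)$-blownup tree, or an $r$-degenerate bipartite graph of complexity at most $2$, then $\ex(n,H)=O(n^{2-\frac1r})$.
\end{theorem}

Jiang and Longbrake \cite{JL} gave a counting version of the first statement. Brada\v{c}, Janzer, Sudakov and Tomon \cite{BJST} proved the conjecture for planar grids, and Wang and Yang \cite{WY} proved it for their star-flip graphs, which include the Cartesian products of two trees. In 2026, however, the conjecture was shown to be false.

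\begin{theorem}[OpenAI \cite{OpenAI}]\label{openai}
There exist a $2$-degenerate bipartite graph $H$ and some $\eps>0$ such that $\ex(n,H)=\Omega(n^{3/2+\eps})$.
\end{theorem}

It remains to find out what the correct exponent is. We study this question for the graphs that arise when the blocks are removed from the definition of a blownup tree, so that each vertex chooses its $r$ neighbours freely from the whole previous generation.

\begin{defi}\label{layered}
A graph $H$ is \emph{$r$-layered} if $V(H)$ has a partition into \emph{layers} $V_0,V_1,\ldots,V_\ell$ such that every edge joins two consecutive layers, and for $1\le i\le\ell$ every vertex of $V_i$ has at most $r$ neighbours in $V_{i-1}$.
\end{defi}

Such a graph is bipartite and $r$-degenerate, and every $(r,t)$-blownup tree is $r$-layered. Our first result is an upper bound for the whole class.

\begin{theorem}\label{upper}
Let $H$ be an $r$-layered graph on $h\ge2$ vertices. Then
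$$\ex(n,H)\le rh^2\,n^{2-\frac1{r+2}}.$$
If $H$ has at most three layers, then $\ex(n,H)\le rh^2\,n^{2-\frac1{r+1}}$.
\end{theorem}

Our second result shows that the exponent $2-\frac1{r+1}$ cannot be lowered. Take $2^{(r+1)t}$ disjoint copies of $K_{r,t}$, and consider the union of their parts of size $t$. For every pair of vertices in this union, add a new vertex adjacent to both. Call the resulting graph $H_{r,t}$. For $r\ge2$ it is $r$-layered with three layers.

\begin{theorem}\label{lower}
For all $r\ge2$ and $t\ge4$,
$$\ex(n,H_{r,t})=\Omega\Big(n^{2-\frac{r+t}{(r+1)t-4}}\Big).$$
\end{theorem}

This contradicts Conjecture \ref{erdos} as soon as $t>r^2+4$, and the exponent tends to $2-\frac1{r+1}$ as $t\to\infty$. The complete bipartite subgraphs play no essential role.

\begin{theorem}\label{girth}
For every $r\ge2$, $g\ge3$ and $\eps>0$, there is an $r$-layered graph $H$ with three layers and girth greater than $g$ such that
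$$\ex(n,H)=\Omega\big(n^{2-\frac1{r+1}-\eps}\big).$$
\end{theorem}

For $r=2$, this raises the exponent in Theorem \ref{openai} to $5/3-\eps$. It also refutes a conjecture of Conlon (see \cite[Conjecture 1.2]{ST}) that every $C_4$-free $2$-degenerate bipartite graph has Tur\'an number $O(n^{3/2-\delta})$ for some $\delta>0$. We recall an informal announcement, for which we have no reference, that the method of \cite{OpenAI} extends to all $r$ with a gain in the exponent of a small constant times $r^{-2}$. We therefore claim no priority for the mere failure of the conjecture when $r\ge3$. The gain here is $\frac1{r(r+1)}-\eps$, and for three layers it is optimal.

\begin{cor}\label{exact}
Let $r\ge2$. The least $\alpha$ such that $\ex(n,H)=O(n^\alpha)$ for all $r$-layered graphs $H$ with three layers is $2-\frac1{r+1}$. With no restriction on the number of layers, the least such $\alpha$ lies between $2-\frac1{r+1}$ and $2-\frac1{r+2}$.
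\end{cor}

An $r$-layered graph with three layers has complexity at most $3$: if $m$ is large, then $V_i$ can be placed among the vertices added in round $i+1$. So Theorem \ref{lower} also shows that complexity $2$ cannot be replaced by complexity $3$ in Theorem \ref{gjn}, for any $r\ge2$.

The Cartesian product of $d$ rooted trees is $d$-layered, the layer of a vertex being the sum of the depths of its coordinates. This gives the following consequence of Theorem \ref{upper}.

\begin{cor}\label{grid}
For any trees $T_1,\ldots,T_d$, we have $\ex(n,T_1\Box\cdots\Box T_d)=O(n^{2-\frac1{d+2}})$.
\end{cor}

For the $d$-dimensional grid, the exponent conjectured in \cite{BJST} is $2-\frac1d$, while F\"uredi's theorem gives $2-\frac1{2d}$.

Finally, the block condition in Theorem \ref{gjn} can be relaxed in another way with no loss in the exponent.

\begin{defi}\label{switching}
Start with a copy of $K_{r,r}$ with parts $A$ and $B$, and declare the pair $(A,B)$ \emph{active}. Repeatedly choose an active pair $(P,S)$ and do one of the following.
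\begin{enumerate}[(a)]
\item Add a new vertex $x$ with neighbourhood $P$, and declare $(P,S\cup\{x\})$ active.
\item Choose an $r$-set $R\subset S$, and declare $(R,P)$ active.
\end{enumerate}
Active pairs stay active. Any subgraph of a graph obtained in this way is called an \emph{$r$-switching graph}.
\end{defi}

\begin{theorem}\label{switch}
Every $r$-switching graph $H$ satisfies $\ex(n,H)=O(n^{2-\frac1r})$. All the graphs in Theorem \ref{gjn} are $r$-switching, and so are all bipartite graphs of treewidth at most $r$.
\end{theorem}

Section \ref{proofs} contains the proofs of Theorems \ref{upper}, \ref{lower}, \ref{girth} and \ref{switch}, in this order. Section \ref{remarks} describes what remains open.

We close the introduction with an outline of the methods. To prove Theorem \ref{upper}, we run a random walk $a_0,a_1,\ldots$ in the host graph and map $V_i$ into the neighbourhood of $a_i$. Then $a_i$ is always an available image for a vertex of $V_{i+1}$, and we use a fresh sample from its conditional distribution instead. Resampling of this kind, with collisions controlled by the largest atom of the distribution, appears in the work of Wang and Yang \cite{WY}, where the relevant vertices always have the law of a branching random walk. Here they do not, and the main step is to show that the images of $r$ vertices of $V_i$ still reveal little about $a_i$.

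For the lower bounds, the host is a random sample of vertices from a high tensor power of a fixed graph. The idea of testing a layered graph against a randomly thinned high-dimensional host comes from \cite{OpenAI}, where the host is defined by Hamming distance and analysed using entropy. We use points and hyperplanes in a binary affine space. In this host, asking that the vertices of a large set have pairwise common neighbours costs about as much as giving each of them one more edge. Hence $H_{r,t}$ is almost as hard to find as $K_{r+1,t}$. The proof of Theorem \ref{switch} is a short variation on the argument of \cite{GJN}.

\section{The proofs}\label{proofs}

We write $N(u)$ for the neighbourhood of a vertex $u$ and $d(u)$ for its size. For a tuple $\mathbf u$ of vertices, $N(\mathbf u)$ is the common neighbourhood and $d(\mathbf u)$ is its size. If $f$ is a map and $R$ is a subset of its domain, then $f_R$ denotes the tuple $(f(v))_{v\in R}$. For random variables $A$ and $Z$ with finite ranges, let
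$$\gamma(A\mid Z)=\sum_z\max_u\PP(A=u,\,Z=z)=\mathbb E\Big[\max_u\PP(A=u\mid Z)\Big].$$
This is the best probability with which $A$ can be guessed from $Z$. For any event $\mathcal E$,
\begin{equation}\label{truncate}
\gamma(A\mid Z)\le\PP(\mathcal E^c)+\sum_z\max_u\PP(A=u,\,Z=z,\,\mathcal E).
\end{equation}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $V_0,\ldots,V_\ell$ be the layers of $H$. By adding empty layers, we may assume that $\ell\ge2$. Put $s=r+1$ if $\ell=2$, and $s=r+2$ otherwise. Let $C=rh^2$ and $\eps=1/C$. For $v\in V_i$ with $i\ge1$, let $P(v)$ be the set of neighbours of $v$ in $V_{i-1}$.

A graph with $n_0$ vertices and more than $Cn_0^{2-1/s}$ edges has a subgraph $G$ with minimum degree at least $Cn_0^{1-1/s}$. Let $G$ have $n\le n_0$ vertices and minimum degree $pn$. Then $p\le1$ and
\begin{equation}\label{density}
np^s\ge C^s\ge C^{r+1}.
\end{equation}
Set $\kappa(x,y)=1/d(x)$ if $xy\in E(G)$, and $\kappa(x,y)=0$ otherwise. Thus $\kappa(x,y)\le1/(pn)$ for all $x,y$.

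We construct random vertices $a_0,\ldots,a_{\ell-1}$ and a random map $f:V(H)\to V(G)$. Within a layer, the vertices are treated one at a time. Each choice is made from the stated distribution using fresh randomness, and conditional distributions refer to the part of the experiment that has already been defined.
\begin{enumerate}[(1)]
\item Choose $a_0$ uniformly from $V(G)$. For each $v\in V_0$, choose $f(v)$ uniformly from $N(a_0)$.
\item For $i=1,\ldots,\ell-1$ in turn, first choose $a_i$ uniformly from $N(a_{i-1})$. Then, for each $v\in V_i$, choose $f(v)$ from the conditional distribution of $a_{i-1}$ given the observed values of $f_{P(v)}$ and $a_i$.
\item For each $v\in V_\ell$, choose $f(v)$ from the conditional distribution of $a_{\ell-1}$ given the observed value of $f_{P(v)}$.
\end{enumerate}

We have $f(V_0)\subset N(a_0)$. Suppose that $1\le i\le\ell-1$ and that $f(V_{i-1})\subset N(a_{i-1})$ always holds. Then, for $v\in V_i$, the vertex $a_{i-1}$ is always adjacent to $a_i$ and to every entry of $f_{P(v)}$. The same is therefore true of every vertex in the support of the conditional distribution, and in particular of $f(v)$. By induction, $f(V_i)\subset N(a_i)$ for all $i<\ell$. The same reasoning applies to $f_{P(v)}$ in step (3), so $f$ is a graph homomorphism.

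Injectivity will follow from the next claim.

\begin{claim}\label{hidden}
Let $R\subset V_i$ with $|R|\le r$.
\begin{enumerate}[(i)]
\item If $i=0$, then $\gamma(a_0\mid f_R,a_1)\le\dfrac1{np^{r+1}}$.
\item If $1\le i\le\ell-1$, then $\gamma(a_i\mid f_R)\le r\eps+\dfrac1{\eps^rnp^{r+1}}$.
\item If $1\le i\le\ell-2$, then $\gamma(a_i\mid f_R,a_{i+1})\le r\eps+\dfrac1{\eps^rnp^{r+2}}$.
\end{enumerate}
\end{claim}

\begin{proof}
For (i), each value of $(a_0,f_R,a_1)$ has probability at most $n^{-1}(pn)^{-|R|-1}$, and $(f_R,a_1)$ takes at most $n^{|R|+1}$ values.

Now let $1\le i\le\ell-1$. For $v\in R$, write $Z_v=f_{P(v)}$. For each value $z$ that $Z_v$ takes with positive probability, define
$$\pi_v(u\mid z)=\PP(a_{i-1}=u\mid Z_v=z),\qquad q_v(y\mid z)=\PP(a_i=y\mid Z_v=z).$$
Given $a_{i-1}$, the vertex $a_i$ is independent of $Z_v$. Hence, whenever $q_v(y\mid z)>0$, Bayes' formula gives
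\begin{equation}\label{bayes}
\PP(a_{i-1}=u\mid Z_v=z,\,a_i=y)=\pi_v(u\mid z)\,\frac{\kappa(u,y)}{q_v(y\mid z)}.
\end{equation}
Let $\mathcal E$ be the event that $q_v(a_i\mid Z_v)\ge\eps/n$ for all $v\in R$. Given $Z_v=z$, the vertices $y$ with $q_v(y\mid z)<\eps/n$ have total probability at most $\eps$. So $\PP(\mathcal E^c)\le r\eps$.

Let $\mathcal F$ record all the choices made before $a_i$. Condition on $\mathcal F=\omega$. This fixes $a_{i-1}=x$ and $Z_v=z_v$ for every $v\in R$, and whether $\mathcal E$ holds now depends only on the value $y$ of $a_i$. If $\mathcal E$ holds for $y$, then the fraction in (\ref{bayes}) is at most $\frac1{pn}\cdot\frac n\eps=\frac1{\eps p}$. Moreover, $\kappa(x,y)\le1/(pn)$, and the vertices $f(v)$ with $v\in R$ are independent given $\mathcal F$ and $a_i$. Therefore, for every $y$ and every $\mathbf u=(u_v)_{v\in R}$,
\begin{equation}\label{key}
\PP(a_i=y,\,f_R=\mathbf u,\,\mathcal E\mid\mathcal F=\omega)\le\frac1{pn}\cdot\frac1{(\eps p)^r}\prod_{v\in R}\pi_v(u_v\mid z_v).
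\end{equation}
The right-hand side does not depend on $y$, and its sum over $\mathbf u$ is $1/(\eps^rnp^{r+1})$. Averaging over $\omega$, we obtain
$$\sum_{\mathbf u}\max_y\PP(a_i=y,\,f_R=\mathbf u,\,\mathcal E)\le\frac1{\eps^rnp^{r+1}},$$
and (ii) follows from (\ref{truncate}).

For (iii), specifying in addition that $a_{i+1}=x'$ multiplies the left-hand side of (\ref{key}) by $\kappa(y,x')\le1/(pn)$. There are $n$ choices of $x'$, so the bound on the sum is multiplied by $1/p$.
\end{proof}

Let $v$ and $v'$ be distinct vertices of $H$, with $f(v')$ chosen before $f(v)$. If $v\in V_0$, then $\PP(f(v)=f(v'))\le1/(pn)$. Otherwise, given all earlier choices, the probability that $f(v)=f(v')$ is at most the largest atom of the distribution from which $f(v)$ is drawn. Taking expectations, we see that $\PP(f(v)=f(v'))$ is at most $\gamma(a_{i-1}\mid f_{P(v)},a_i)$ if $v\in V_i$ with $1\le i\le\ell-1$, and at most $\gamma(a_{\ell-1}\mid f_{P(v)})$ if $v\in V_\ell$.

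Apply Claim \ref{hidden} with $R=P(v)$, and note that part (iii) is needed only when $\ell\ge3$. In every case, (\ref{density}) gives
$$\PP(f(v)=f(v'))\le r\eps+\frac1{\eps^rnp^s}\le\frac rC+\frac1C\le\frac2{h^2}.$$
Since $\binom h2\cdot\frac2{h^2}<1$, the map $f$ is injective with positive probability.
\end{proof}

Both lower bounds come from one lemma. Let $F$ be a bipartite graph with parts $U$ and $W$. Let $F_1,\ldots,F_k$ be disjoint copies of $F$, let $W_i$ be the copy of $W$ in $F_i$, and let $\Gamma$ be a graph on $W_1\cup\dots\cup W_k$. We write $H(F,\Gamma)$ for the graph obtained from $F_1\cup\dots\cup F_k$ by adding, for each edge $ww'$ of $\Gamma$, a new vertex adjacent to $w$ and $w'$. The edges of $\Gamma$ themselves are not added.

\begin{lemma}\label{apex}
Let $v=|V(F)|$, $D=e(F)+|W|$ and $\eta=2^{-D}/D$. Suppose that $D>v+4$, that $k\ge2^D$, and that $\Gamma$ has an edge between any two disjoint sets of at least $\eta k$ vertices each. Then
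$$\ex(n,H(F,\Gamma))=\Omega\big(n^{2-\frac v{D-4}}\big).$$
\end{lemma}

\begin{proof}
Write $H=H(F,\Gamma)$ and $F^*=F_1\cup\dots\cup F_k$. Define a graph $B$, with loops allowed, on the vertex set $\FF_2^D\times\FF_2$ by joining $(a,\alpha)$ to $(b,\beta)$ when
$$\alpha+\beta=a\cdot b.$$
Every vertex is adjacent to exactly half of $V(B)$. Crucially, $(b,0)$ and $(b,1)$ have no common neighbour.

\begin{claim}\label{onecoord}
A uniformly random map $\varphi:V(F^*)\to V(B)$ extends to a homomorphism $H\to B$ with probability at most $2^{-(D-4)k}$.
\end{claim}

\begin{proof}
Write $\varphi(w)=(b_w,\beta_w)$. For a function $\psi:\FF_2^D\to\FF_2$, say that $F_i$ \emph{obeys} $\psi$ if $\varphi$ is a homomorphism on $F_i$ and $\beta_w=\psi(b_w)$ for all $w\in W_i$.

Suppose that $\varphi$ extends to $H$. For each $b\in\FF_2^D$, no edge of $\Gamma$ joins a vertex with image $(b,0)$ to a vertex with image $(b,1)$. Hence we can choose $\psi(b)$ so that fewer than $\eta k$ vertices of $\Gamma$ have image $(b,\psi(b)+1)$. In total, fewer than $2^D\eta k=k/D$ vertices $w$ of $\Gamma$ have $\beta_w\ne\psi(b_w)$. So at least $(1-1/D)k$ of the copies $F_i$ obey $\psi$.

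Now fix $\psi$ and $i$. The equations $\beta_w=\psi(b_w)$ hold for all $w\in W_i$ with probability $2^{-|W|}$. Given this, the vectors $b_w$ with $w\in W_i$ are still independent and uniform, so they are linearly dependent with probability at most $2^{|W|-D}=2^{-e(F)}$. If they are linearly independent, then the edges of $F_i$ impose $e(F)$ independent linear equations on the images of the remaining vertices of $F_i$, and these hold with probability $2^{-e(F)}$. Thus $F_i$ obeys $\psi$ with probability at most $2^{-|W|}\cdot2\cdot2^{-e(F)}=2^{1-D}$. For fixed $\psi$, these events are independent for different $i$.

There are $2^{2^D}\le2^k$ choices of $\psi$, and at most $2^k$ choices for the set of copies obeying it. Hence the probability that $\varphi$ extends is at most
$$4^k\cdot2^{-(D-1)(1-1/D)k}\le2^{-(D-4)k}.\qedhere$$
\end{proof}

Let $n$ be large, and let $m$ be the least integer with $2^m\ge(2n)^{v/(D-4)}$. Give each element of $\{1,\ldots,n\}$ an independent, uniformly random label in $V(B)^m$. Let $G$ be the graph in which two distinct elements are adjacent if their labels are adjacent in $B$ in all $m$ coordinates.

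If $G$ contains $H$, then there is an injection $V(F^*)\to V(G)$ for which, in each of the $m$ coordinates, the labels define a map $V(F^*)\to V(B)$ that extends to a homomorphism $H\to B$. For a fixed injection, these $m$ maps are independent and uniform. By Claim \ref{onecoord},
$$\PP(G\text{ contains }H)\le n^{kv}\,2^{-(D-4)km}\le2^{-kv}\le\tfrac12.$$

Each pair is an edge of $G$ with probability $2^{-m}$, and these events are pairwise independent because $B$ is regular. So $e(G)$ has mean $\mu=\binom n22^{-m}=\Omega(n^{2-v/(D-4)})$ and variance at most $\mu$. As $\mu\to\infty$, Chebyshev's inequality shows that $e(G)\ge\mu/2$ with probability $1-o(1)$. Hence some outcome is $H$-free and has at least $\mu/2$ edges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Apply Lemma \ref{apex} with $F=K_{r,t}$, $|W|=t$, $k=2^{(r+1)t}$ and $\Gamma$ complete. Here $v=r+t$ and $D=(r+1)t$, and $D>v+4$ because $r(t-1)>4$.
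\end{proof}

\begin{proof}[Proof of Theorem \ref{girth}]
Let $t\ge4$ be so large that $\frac{t+1}{(r+1)t-4}<\frac1{r+1}+\eps$. Erd\H{o}s and Sachs \cite{ES} showed that regular graphs of any given degree and arbitrarily large girth exist. By passing to the bipartite double cover, we obtain an $rt$-regular bipartite graph of girth greater than $g$. Let $U$ be one of its parts. Split each vertex of the other part into $t$ vertices of degree $r$, and call the set of new vertices $W$. Splitting does not decrease the girth, so the resulting graph $F$ has girth greater than $g$. In the notation of Lemma \ref{apex}, we have $v=(t+1)|U|$ and $D=(r+1)t|U|$. Hence $D>v+4$ and $\frac v{D-4}<\frac1{r+1}+\eps$.

For any $\Gamma$, the graph $H(F,\Gamma)$ is $r$-layered with three layers. We find a suitable $\Gamma$ by the usual deletion method. Let $c=16|W|/\eta^2$, let $k$ be large, and include each pair from $W_1\cup\dots\cup W_k$ in $\Gamma$ independently with probability $c/k$. The expected number of edges between two disjoint sets of size at least $\eta k$ is at least $16|W|k$. By the Chernoff bound, there are fewer than $8|W|k$ such edges with probability at most $e^{-2|W|k}$. There are at most $4^{|W|k}$ pairs of sets, so with probability $1-o(1)$ every such pair is joined by at least $8|W|k$ edges.

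Let $\Gamma'$ be the multigraph obtained from $\Gamma$ by identifying each $W_i$ to a single vertex. We regard loops and pairs of parallel edges as cycles of length $1$ and $2$. The expected number of cycles of length $j$ in $\Gamma'$ is at most $k^j(|W|^2c/k)^j$, which does not depend on $k$. So with probability $1-o(1)$ there are fewer than $k$ cycles of length at most $g$. Fix an outcome with both properties, and delete one edge from each of these cycles. The remaining graph $\Gamma$ satisfies the hypothesis of Lemma \ref{apex}.

A cycle of length at most $g$ in $H(F,\Gamma)$ cannot lie inside one $F_i$, so it uses at least one of the added vertices. The corresponding edges form a closed trail of length at most $g$ in $\Gamma'$, and no such trail is left. Thus $H(F,\Gamma)$ has girth greater than $g$, and Lemma \ref{apex} gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{switch}]
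We may assume that $H$ is the whole graph produced in Definition \ref{switching}. Let $h=|V(H)|$, and let $G$ have $n$ vertices and $pn^2/2$ edges, where $np^r\ge h^2$. It suffices to find $H$ in $G$. The number of homomorphisms $K_{r,r}\to G$ is $M=\sum_{\mathbf u\in V(G)^r}d(\mathbf u)^r$, and two applications of convexity give $M\ge n^{2r}p^{r^2}$.

Let $f$ be a uniformly random homomorphism on the initial $K_{r,r}$. Whenever a vertex $x$ is added with neighbourhood $P$, choose $f(x)$ uniformly from $N(f_P)$. Every active pair $(P,S)$ has the following property: $\PP(f_P=\mathbf u)=d(\mathbf u)^r/M$, and given $f_P$, the images of the vertices of $S$ are independent and uniform in $N(f_P)$. Indeed, for $|S|=r$ this says exactly that $(f_P,f_S)$ is a uniformly random homomorphism of $K_{r,r}$, which is symmetric in $P$ and $S$. So the property holds initially and is preserved by (b). It is clearly preserved by (a).

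Given all earlier images, the image of an added vertex is uniform in $N(f_P)$ for some active pair $(P,S)$. The same holds for a vertex of the initial $K_{r,r}$ given the other $2r-1$ images, since both $(A,B)$ and $(B,A)$ have the property above. Hence, by H\"older's inequality, any two vertices have the same image with probability at most
$$\frac1M\sum_{\mathbf u:\,d(\mathbf u)>0}d(\mathbf u)^{r-1}\le nM^{-1/r}\le\frac1{np^r}\le\frac1{h^2}.$$
So $f$ is injective with positive probability.

It remains to check the examples. A blownup tree is built by applying (b) to the $r$-set to which a block is attached, and then adding the block by (a). For complexity $2$, use (a) to add the first-round vertices to $(A,B)$ and to $(B,A)$. Each colour class of the resulting graph is then the second member of an active pair, so (b) and (a) produce the second round.

Finally, let $H$ be bipartite of treewidth at most $r$. Then $H$ has a supergraph $H'$ on the same vertex set, and a vertex ordering, such that the earlier $H'$-neighbours of each vertex $x$ form a clique $K(x)$ of $H'$ of size at most $r$. We add the vertices of $H$ in this order, each to its own colour class, so that every clique of $H'$ on the vertices added so far lies in $P\cup S$ for some active pair $(P,S)$. To add $x$, take such a pair for $K(x)$. Applying (b) once or twice gives an active pair $(P',S')$ with $K(x)\subset P'\cup S'$ and with $P'$ in the colour class opposite to $x$. Now add $x$ to this pair by (a). This creates all edges of $H$ from $x$ to earlier vertices, and every new clique lies in $P'\cup S'\cup\{x\}$.
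\end{proof}

\section{Concluding remarks and open problems}\label{remarks}

By Theorem \ref{lower}, the strongest version of Conjecture \ref{erdos} that could still be true is the following.

\begin{prob}\label{open}
Does every $r$-degenerate bipartite graph $H$ satisfy $\ex(n,H)=O(n^{2-\frac1{r+1}})$?
\end{prob}

We have been unable to prove or disprove this. Theorem \ref{upper} gives a positive answer for three layers, and misses by one in the denominator for four or more. The loss occurs in (\ref{key}), where we condition on $a_{i-1}$ and thereby confine $a_i$ to a set that may have only $pn$ vertices.

For graphs that are not layered, our argument does not apply. If a vertex has earlier neighbours in several layers, then the vertex being resampled must be adjacent to all of them, so it cannot be a fresh step of the walk. The best exponent valid for all $r$-degenerate bipartite graphs is therefore only known to lie between $2-\frac1{r+1}$ and $2-\frac1{4r}$. A natural first case of Problem \ref{open} is that of graphs of complexity $3$, where a positive answer would be tight.

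\end{document}
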